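\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathcal{E}}
\def\L{\mathcal{L}}
\def\A{\mathcal{A}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\dist{\operatorname{dist}}
\def\Ad{\operatorname{Ad}}
\def\Id{\operatorname{Id}}
\def\e{\epsilon}
\def\a{\alpha}
\def\b{\beta}
\def\la{\lambda}

\begin{document}

\title[Linear cocycles over higher rank Anosov actions]
{Classification of linear cocycles over higher rank Anosov actions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify H\"older continuous linear cocycles over Anosov actions of $\Z^k$ on tori without rank one factors. No bunching, smallness, or condition on the periodic data is assumed. All invariant measures give the same Lyapunov exponents, the Oseledets splitting is H\"older continuous, and on a finite cover the cocycle is a sum of constant cocycles twisted by theta line bundles. For totally nonsymplectic actions there is no twisting: on a finite cover, every H\"older or $C^\infty$ cocycle with values in a real algebraic group is cohomologous to a constant one in the same regularity class.
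\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A linear cocycle over a group action is a lift of the action to a vector bundle by maps that are linear on the fibers. The basic problem is to describe such lifts up to a continuous change of frame. The derivative of a smooth action is the main example, and for this reason the problem is central to rigidity theory.

Over a single hyperbolic or partially hyperbolic diffeomorphism there is no classification, but there is a structure theory under additional hypotheses. Kalinin and Sadovskaya \cite{KS13} showed that a fiber bunched cocycle with one Lyapunov exponent has, up to a finite cover and a power, a continuous invariant flag with conformal factors. Over an Anosov diffeomorphism they obtained polynomial growth for cocycles with one exponent at each periodic orbit. They proposed these results as tools for rigidity of hyperbolic systems and actions. In applications, much of the work goes into splitting a given cocycle into pieces that satisfy such hypotheses. This has been done, for example, when the periodic data are prescribed \cite{DG,KS26}.

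Over an Anosov action of a higher rank abelian group one expects that no hypothesis on the cocycle is needed. Katok and Spatzier \cite{KSp} proved that H\"older and smooth $\R^l$-valued cocycles over the standard actions are cohomologous to constant ones. Katok, Ni\c tic\u a, and T\"or\"ok \cite{KNT} obtained such results for Lie group valued cocycles close to the identity over totally nonsymplectic actions. Their geometric method was developed further in \cite{NT,DK,DX}; see also the book \cite{KN}. It is based on holonomies along stable foliations, and so it requires smallness or bunching. A general cocycle has no holonomies and no continuous invariant splitting to start from. To our knowledge, the problem for general matrix cocycles has remained open, even for Cartan actions on $\T^3$.

In this paper we solve it for all Anosov actions on tori without rank one factors. We show that every H\"older cocycle splits continuously into cocycles that have one exponent for all invariant measures. Thus the hypotheses of \cite{KS13} hold automatically on each piece. We then identify the pieces. On a finite cover they are constant, apart from twisting by explicit line bundles which can occur only if the action virtually preserves an alternating form. We also show that a H\"older conjugacy between a smooth cocycle and a constant one is smooth.

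The main step is to prove that the exponents at every periodic point are those of the Haar measure. We establish two opposite inequalities. The first holds for all elements of the action. It combines a measurable form of the argument of \cite{KNT} with an idea of Butler \cite{Bu}, which is to attach a typical past and a typical future to a given orbit segment. The second holds only on the walls of the Weyl chambers. It comes from averaging along a foliation that is neutral on the wall, in the spirit of Brown, Fisher, and Hurtado \cite{BFH}. Convexity then forces equality everywhere. For the derivative of a smooth action, uniform estimates across the walls were obtained by other methods by Fisher, Kalinin, and Spatzier \cite{FKS} and by Rodriguez Hertz and Wang \cite{RW}. Our regularity argument shares with these papers the use of elements close to a wall.

Section \ref{prelim} contains the background, Section \ref{statements} the results, and Section \ref{proofs} their proofs.

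%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions and notations}\label{prelim}

Throughout, $\T=\R^n/\Z^n$ and $\mu$ is its Haar measure. The letter $C$ denotes positive constants which may change from line to line.

\subsection{Higher rank actions}
Let $\a:\Z^k\to GL(n,\Z)$, $a\mapsto\a_a$, be a homomorphism. It acts on $\R^n$ and on $\T$. The logarithms of the moduli of the joint eigenvalues extend to linear functionals on $\R^k$, the {\em Lyapunov functionals} of $\a$. An element $a$ is {\em Anosov} if none of them vanishes at $a$. In this case $\R^n=V^s_a\oplus V^u_a$ is the splitting into the contracted and expanded subspaces. The action is Anosov if it has an Anosov element.

For a Lyapunov functional $\la$, the {\em coarse space} $V_\la\subset\R^n$ is the sum of the generalized eigenspaces whose functionals are positive multiples of $\la$. Two coarse spaces are {\em opposite} if their functionals are negatively proportional. Any two coarse spaces that are not opposite lie in a common $V^s_a$. The action is {\em totally nonsymplectic} (TNS) if it has no opposite coarse spaces. We denote by $V'_\la$ the sum of the coarse spaces whose functionals are not proportional to $\la$.

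A {\em rank one factor} is a nontrivial quotient torus on which a finite index subgroup of $\Z^k$ acts through a cyclic group.

\begin{lemma}\label{algebra}
Let $\a$ be an Anosov action without rank one factors.
\begin{itemize}
\item[(a)] For each $\la$ there is $A$ such that, for all small $t>0$, the ball of radius $t^{-A}$ in $V'_\la$ projects to a $t$-dense subset of $\T$.
\item[(b)] There is an invariant splitting $\Q^n=U_1\oplus\dots\oplus U_r$ with the following property. The action on the subtorus $\T_i$ spanned by $U_i$ has no rank one factors, it has two non-proportional Lyapunov functionals, and each of its coarse spaces is dense in $\T_i$.
\end{itemize}
\end{lemma}

\begin{proof}
The commutative $\Q$-algebra generated by $\a$ is a product of local algebras, and this gives the spaces $U_i$. All composition factors of $U_i$ are isomorphic to one number field, on which $\Z^k$ acts by units. Hence all nonzero quotients of $U_i$ have the same set of Lyapunov functionals, also after passing to a finite index subgroup. These functionals are not all proportional. Otherwise the logarithmic images of the units would form a discrete subgroup of a line, and we would get a rank one factor.

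The closure of a sum of coarse spaces is an invariant subtorus, and the quotient by it has none of the corresponding functionals. This proves (b) and the density of $V'_\la$. The space $V'_\la$ has a basis with algebraic coordinates, so Liouville's inequality gives $\|\zeta|_{V'_\la}\|\ge C^{-1}|\zeta|^{-C}$ for all nonzero integer covectors $\zeta$. Now (a) follows by averaging the Fourier series of a bump function of width $t$ over a ball in $V'_\la$.
\end{proof}

\subsection{Linear cocycles}
Let $\E$ be a H\"older continuous real vector bundle of rank $d$ over $\T$, with a H\"older Riemannian metric. A {\em H\"older linear cocycle} over $\a$ is a family of H\"older bundle automorphisms $F_a$ covering $\a_a$ such that $F_{a+b}=F_a\circ F_b$. We write $F_{a,x}:\E_x\to\E_{\a_ax}$ for the map of the fiber. Fibers at nearby points are compared using H\"older identifications as in \cite[Section 2.2]{KS13}, which we omit from the notation. H\"older exponents are not fixed, and $\b\in(0,1)$ denotes one that is valid for the objects at hand.

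Two cocycles are {\em conjugate} if they are intertwined by a bundle isomorphism covering the identity. A {\em constant} cocycle is one of the form $(x,w)\mapsto(\a_ax,\rho(a)w)$, where $\rho$ is a representation of $\Z^k$.

For $q\in\N$ the action lifts to the finite cover $\T^{(q)}=\R^n/q\Z^n$, and cocycles can be pulled back to it. Let $\omega$ be an alternating form on $\R^n$ with even integer values on $q\Z^n$. The {\em theta bundle} $\Theta_\omega$ over $\T^{(q)}$ is the quotient of $\R^n\times\C$ by the relations
\begin{equation}\label{theta}
(z,w)\sim(z+m,\,e^{\pi i\omega(z,m)}w),\qquad m\in q\Z^n .
\end{equation}
Over the subgroup of $\Z^k$ that preserves $\omega$, the maps $(z,w)\mapsto(\a_az,w)$ define an isometric cocycle on this bundle. We denote it by $\Theta_\omega$ as well.

\subsection{Lyapunov exponents}
By the Oseledets theorem for $\Z^k$ actions \cite{BRW}, there are linear functionals $\chi^\mu_1,\dots,\chi^\mu_d$ on $\R^k$ such that for every $a$ the Lyapunov exponents of $F_a$, with multiplicities, equal $\chi^\mu_i(a)$ at $\mu$-a.e.\ point. The periodic points of an Anosov element are exactly the rational points of $\T$. The stabilizer of a rational point $p$ has finite index and acts linearly on $\E_p$. The logarithms of the moduli of its joint eigenvalues define functionals $\chi^p_1,\dots,\chi^p_d$. For $t\in\R^k$ we denote by $s^\mu_j(t)$ the sum of the $j$ largest of the numbers $\chi^\mu_i(t)$, and we define $s^p_j(t)$ similarly. These are the top exponents of the exterior power $\Lambda^jF$.

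We use the following two results. The first is written in \cite{K} for trivial bundles, and it holds with the same proof for H\"older bundles, as used in \cite{KS13}.

\begin{theorem}\cite[Theorems 1.3, 1.4]{K}\label{kalinin}
Let $a$ be Anosov. The Lyapunov exponents of $F_a$ for any ergodic $\a_a$-invariant measure are limits of those of periodic orbits. If all periodic exponents are at most $L$, then for every $\e>0$ there is $C_\e$ such that $\|F_{ja,x}\|\le C_\e e^{j(L+\e)}$ for all $x\in\T$ and $j\ge0$.
\end{theorem}

\begin{theorem}\cite[Theorem A]{BG}\label{BG}
Suppose that the ratio of the $(i+1)$-st and the $i$-th largest singular values of $F_{ja,x}$ tends to zero exponentially as $j\to\infty$, uniformly in $x$. Then $F_a$ has a dominated splitting whose dominating sub-bundle has dimension $i$.
\end{theorem}

Such a splitting is unique, and for a H\"older cocycle it is H\"older. We also recall an elementary fact. Let $B$ be an invertible matrix with spectral radius $e^s$ and let $\e>0$. Then all matrices $B_1,\dots,B_j$ sufficiently close to $B$ satisfy
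\begin{equation}\label{perturb}
C^{-1}e^{j(s-\e)}\le\|B_j\cdots B_1\|\le Ce^{j(s+\e)},
\end{equation}
with $C$ independent of $j$. The upper bound follows from a choice of norm. The lower bound follows from invariance of a cone around the sum of the generalized eigenspaces of largest modulus.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Statements of results}\label{statements}

\noindent{\bf Standing assumptions.}
{\em The action $\a$ of $\Z^k$ on $\T$ by automorphisms is Anosov and has no rank one factors; $F$ is a H\"older linear cocycle over $\a$ on a vector bundle $\E$ of rank $d$.}
\vskip.3cm

Our first result says that the Oseledets splitting is continuous and that growth along it is uniform.

\begin{theorem}[Rigidity of Exponents]\label{exponents}
There exist distinct linear functionals $\chi_1,\dots,\chi_l$ on $\R^k$, a H\"older $F$-invariant splitting $\E=\E^1\oplus\dots\oplus\E^l$, and a constant $C$ such that for all $a\in\Z^k$ and all unit vectors $w\in\E^i$
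$$
C^{-1}(1+|a|)^{-(d-1)}\le e^{-\chi_i(a)}\,\|F_aw\|\le C(1+|a|)^{d-1}.
$$
In particular, all invariant measures give the same Lyapunov exponents.
\end{theorem}

This is an analog of the reduction and polynomial growth theorems of \cite{KS13}, with no assumption on the cocycle. It fails over a rank one factor already for scalar cocycles. The next theorem describes the cocycle completely.

\begin{theorem}[Classification]\label{classification}
There exist $q\in\N$ and a finite index subgroup $\Gamma\subset\Z^k$ such that, over the action of $\Gamma$ on $\T^{(q)}$, the complexification of $F$ is H\"older conjugate to
$$
(\Theta_{\omega_1}\otimes\rho_1)\oplus\dots\oplus(\Theta_{\omega_r}\otimes\rho_r),
$$
where $\omega_j$ are $\Gamma$-invariant alternating forms with even values on $q\Z^n$ and $\rho_j$ are constant cocycles.

Suppose, in addition, that
\begin{equation}\label{noform}
\text{no nonzero alternating form on $\Q^n$ has a finite $\a$-orbit.}
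\end{equation}
Then the pullback of $F$ itself to $\T^{(q)}$ is H\"older conjugate, over all of $\Z^k$, to a real constant cocycle.
\end{theorem}

A form with a finite orbit can pair only opposite coarse spaces, so \eqref{noform} holds for every TNS action. Without \eqref{noform} the theta bundles do occur, see Section \ref{example}.

\begin{theorem}[Regularity]\label{smooth}
If $\E$ and $F$ are $C^\infty$, then any H\"older conjugacy between $F$ and a constant cocycle is $C^\infty$.
\end{theorem}

Together these results give cocycle rigidity for arbitrary linear algebraic groups, with no smallness assumption.

\begin{corollary}[Cocycle Rigidity]\label{groups}
Suppose that \eqref{noform} holds, for example that $\a$ is TNS. Let $G\subset GL(d,\R)$ be a real algebraic group and let $B:\Z^k\times\T\to G$ be a H\"older function satisfying $B(a+b,x)=B(a,\a_bx)B(b,x)$. Then there are $q\in\N$ and a H\"older map $\Psi:\T^{(q)}\to G$ such that
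$$
B(a,x)=\Psi(\a_ax)\,B(a,0)\,\Psi(x)^{-1}\quad\text{for all }a\in\Z^k,\ x\in\T^{(q)}.
$$
If $B$ is $C^\infty$, then so is $\Psi$.
\end{corollary}

\begin{remark}{\em
An action of $\Z^k$ on $\T$ by diffeomorphisms with an Anosov element is H\"older conjugate to an affine one, by the Franks--Manning theorem. A finite index subgroup then has a fixed point. Hence, if the linearization has no rank one factors, Theorems \ref{exponents} and \ref{classification} apply over this subgroup to all H\"older cocycles. This includes the derivative of a $C^{1+\delta}$ action. We do not treat nilmanifolds or Weyl chamber flows, and we prove smoothness of the conjugacy only in the absence of theta bundles.}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs}\label{proofs}

\subsection{Measurable rigidity of a simple top exponent}\label{measurable}
In this section and the next we fix an Anosov element $a$ and write $f=\a_a$ and $F^j=F_{ja}$. We assume that the top exponent $L$ of $F_a$ with respect to $\mu$ is simple. Later we apply the results to exterior powers.

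Let $\L(x)$ be the top Oseledets line of $F_a$ and let $\E'(x)$ be the sum of the other Oseledets spaces. Each $F_b$ commutes with $F_a$ and is bounded together with its inverse, so it preserves $\L$.

\begin{lemma}\label{tempered}
Let $\psi$ be a measurable function on $\T$. If $\psi\circ f-\psi$ is bounded, then $\psi(f^jx)=o(|j|)$ for a.e.\ $x$. If $\psi\circ\a_b-\psi$ is bounded for every $b$, then $\psi(\a_bx)=o(|b|)$ as $b\to\infty$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
The sequence $\psi(\a_{jb}x)/j$ converges a.e.\ by the Birkhoff theorem, and the limit is zero by recurrence. For the second statement we note that $b\mapsto\psi(\a_bx)$ is Lipschitz. Also, for any $\e>0$ every large $b$ is within $\e|b|$ of a multiple of one of finitely many integer vectors.
\end{proof}

\begin{proposition}\label{section}
There is a measurable section $v$ of $\L$, nonzero a.e., such that $F_av(x)=\pm e^Lv(fx)$.
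\end{proposition}

\begin{proof}
We consider the bounded measurable additive cocycle
$$c_b(x)=\log\|F_{b,x}|_{\L(x)}\|,\qquad b\in\Z^k.$$

{\bf Step 1.} We first derive the H\"older estimate for $\L$ by Brin's argument, see \cite[Section 5.3]{BP}. If $d=1$ we take $K=1$ below. Otherwise let $2\e>0$ be smaller than the gap between the top two exponents, let $\bar F$ be the cocycle induced on $\E/\L$, and set
$$
K(x)=\sup_{j\ge0}\,\max\left\{e^{j(L-\e)}\|F^{-j}_x|_{\L(x)}\|,\ \ e^{-j(L-2\e)}\|\bar F^j_{f^{-j}x}\|\right\}.
$$
This function is finite a.e. By commutativity, $\log K\circ\a_b-\log K$ is bounded for every $b$. Hence $K(\a_bx)=e^{o(|b|)}$ by Lemma \ref{tempered}.

Let $w\in\L(y)$ be a unit vector, and suppose that $f^{-i}x$ and $f^{-i}y$ are close for $0\le i\le j$. Then
$$
\dist(w,\L(x))\le K(x)e^{j(L-2\e)}\|F^{-j}_xw\|\le CK(x)\left(K(y)e^{-\e j}+C^j\dist(x,y)^\b\right).
$$
Taking $j$ to be a small multiple of $|\log\dist(x,y)|$, we find $\gamma>0$ such that
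\begin{equation}\label{holderc}
|c_b(x)-c_b(y)|\le C_b\,K(x)K(y)\dist(x,y)^\gamma
\end{equation}
for all $x,y$ in an invariant set of full measure.

{\bf Step 2.} Suppose that $z$ lies in the stable space of some Anosov element. The elements of $\R^k$ that contract all coarse components of $z$ form an open convex cone. Let $b$ tend to infinity within a bounded distance from a closed convex subcone. By \eqref{holderc}, for a.e.\ $x$ the function $b\mapsto c_b(x+z)-c_b(x)$ has exponentially small increments there. So it has a limit $h(x,z)$, which does not depend on the subcone. For each Anosov element $b$, all $z,z'\in V^s_b$, all $g\in\Z^k$, and a.e.\ $x$ we obtain
\begin{gather}
h(x,z+z')=h(x,z)+h(x+z,z'),\label{cocycleh}\\
c_g(x+z)-c_g(x)=h(x,z)-h(\a_gx,\a_gz).\label{equivh}
\end{gather}

{\bf Step 3.} We extend $h$ to all $z\in\R^n$. Consider the maps
$$\tau_z(x,t)=(x+z,\ t+h(x,z))$$
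of $\T\times\R$, modulo null sets. By \eqref{cocycleh}, $\tau_z$ and $\tau_{z'}$ commute if $z$ and $z'$ lie in coarse spaces that are not opposite.

Let $z\in V_\la$ and let $z'$ lie in the opposite coarse space. The commutator of $\tau_z$ and $\tau_{z'}$ has the form $(x,t)\mapsto(x,t+\eta(x))$. It commutes with the maps $\tau$ for all coarse spaces in $V'_\la$. Hence $\eta$ is invariant under translations by $V'_\la$, and so it is constant by Lemma \ref{algebra}(a). Thus all commutators are central.

For $z\in\R^n$ we define $\tau_z$, and with it $h(x,z)$, by composing the maps for the coarse components of $z$ in a fixed order. The function $h$ is jointly measurable and still satisfies \eqref{equivh}. The commutator of $\tau_z$ and $\tau_{z'}$ is the shift of $t$ by a number $\omega(z,z')$. The function $\omega$ is measurable and additive in each variable, hence bilinear. For $m\in\Z^n$ the map $\tau_m$ covers the identity, and so
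$$
h(x+z,m)-h(x,m)=\pm\,\omega(z,m)\quad\text{for a.e.\ }x.
$$
By recurrence of the translation by $z$, this constant is zero. Hence $\omega=0$ and \eqref{cocycleh} holds for all $z,z'\in\R^n$. Moreover, $h(\cdot,m)$ is a constant $P(m)$, which is additive in $m$. We extend $P$ to a linear functional on $\R^n$.

{\bf Step 4.} By the Fubini theorem there is $x_0$ such that \eqref{cocycleh} holds at $x_0$ for a.e.\ $(z,z')$, and such that $u(x_0+z)=h(x_0,z)-P(z)$ is defined a.e.\ as a function on $\T$. Then $h(x,z)=u(x+z)-u(x)+P(z)$ for a.e.\ $(x,z)$. By \eqref{equivh}, the function $\varphi=c_a+u\circ f-u$ satisfies
$$\varphi(x+z)-\varphi(x)=P(z)-P(\a_az)\quad\text{for a.e.\ }(x,z).$$
The left side is periodic in $z$ and the right side is linear, so both vanish. Thus $\varphi$ is constant, and it equals $L$ by Lemma \ref{tempered}. We take $v$ to be a measurable section of $\L$ of length $e^{-u}$.
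\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A lower bound near every orbit}
We keep the assumptions of Section \ref{measurable}. The next proposition passes from almost every point to every point. The idea of controlling the two ends of an orbit segment separately is due to Butler \cite{Bu}.

\begin{proposition}\label{cut}
There exist $C$ and $\theta<1$ such that for every $x\in\T$ and $N\in\N$ there is $y\in\T$ with
$$
\dist(f^jx,f^jy)\le C\theta^{\min\{j,N-j\}}\ \text{ for }0\le j\le N,\qquad \|F^N_y\|\ge C^{-1}e^{NL}.
$$
\end{proposition}

\begin{proof}
Let $v$ be given by Proposition \ref{section}, and let $\ell(x)$ be the covector with kernel $\E'(x)$ and $\ell(v)=1$. Then $\ell(fx)\circ F_{a,x}=\pm e^L\ell(x)$. We choose norms on $V^s_a$ and $V^u_a$ that are contracted by $f$ and $f^{-1}$ respectively. We fix balls $B^s$ and $B^u$ centered at $0$ in these spaces, so large that $B^s+B^u$ projects onto $\T$.

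We claim that for a.e.\ $x$ the function $\|v\|$ is essentially bounded on $x+2B^u$. Consider the measurable norm
$$
\|w\|_x=|\ell(w)|+\sup_{j\ge0}\,e^{-jL}\|F^j_x(w-\ell(w)v)\|,\qquad w\in\E_x.
$$
It satisfies $\|F_aw\|_{fx}\le e^L\|w\|_x$. The logarithms of $\|v\|$, of $\|\ell\|$, and of $1+\sup_{j\ge0}e^{-jL}\|F^j|_{\E'}\|$ have bounded increments under $f$. By Lemma \ref{tempered} there is a measurable function $D$ such that
$$D(x)^{-1}\|w\|\le\|w\|_x\le D(x)\|w\|\quad\text{and}\quad D(f^jx)=e^{o(|j|)}.$$

Let $y\in x+2B^u$ and write $x_j=f^{-j}x$, $y_j=f^{-j}y$. These points converge to each other exponentially, at a rate $\theta<1$. For all $j$ larger than a constant, the norm of $F_{a,y_j}$ with respect to $\|\cdot\|_{x_j}$ and $\|\cdot\|_{x_{j-1}}$ is at most
$$e^L+C\,D(x_j)D(x_{j-1})\,\theta^{\b j}.$$
The error terms are summable. Hence $\|F^j_{y_j}\|\le C(x)D(x_j)e^{jL}$, where $C(x)$ does not depend on $y$ or $j$. For a.e.\ $y$ this gives
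$$
\|v(y)\|=e^{-jL}\|F^jv(y_j)\|\le C(x)\,D(x_j)\,\|v(y_j)\|.
$$
Choose $R_0$ so that $D\le R_0$ and $\|v\|\le R_0$ on a set of measure greater than $1/2$. For a.e.\ $x$ and a.e.\ $y\in x+2B^u$, the Birkhoff theorem gives arbitrarily large $j$ for which both $x_j$ and $y_j$ are in this set. Therefore $\|v(y)\|\le C(x)R_0^2$, which proves the claim.

The same argument for the adjoint cocycle over $f^{-1}$ shows that $\|\ell\|$ is essentially bounded on $x+2B^s$ for a.e.\ $x$. We fix $R$ so that both essential bounds are at most $R$ for all points in a set $Y$ of positive measure.

Now let $x$ and $N$ be arbitrary. Since $x+B^s+B^u$ covers $Y$, there is a positive measure set of $z\in B^s$ such that $\|v\|\le R$ a.e.\ on $x+z+B^u$. Similarly, there is a positive measure set of $z'\in B^u$ such that $\|\ell\|\le R$ a.e.\ on $f^Nx+z'+B^s$. For such $z$ and $z'$ we set
$$
y=x+z+f^{-N}z',\qquad\text{so that}\quad f^Ny=f^Nx+z'+f^Nz.
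$$
The orbit of $y$ shadows that of $x$ as required. By the Fubini theorem, for almost all of these pairs we have $\|v(y)\|\le R$, $\|\ell(f^Ny)\|\le R$, and $|\ell(F^Nv(y))|=e^{NL}$. Hence $\|F^N_y\|\ge R^{-2}e^{NL}$.
\end{proof}

\begin{corollary}\label{lower}
For every cocycle $F$ as in the standing assumptions, every rational point $p$, and all $t\in\R^k$,
$$s^p_j(t)\ge s^\mu_j(t)\ \text{ for }1\le j\le d,\quad\text{and}\quad s^p_d(t)=s^\mu_d(t).$$
\end{corollary}

\begin{proof}
By continuity and homogeneity we may assume that $t=a$ is an Anosov element fixing $p$. Suppose that $j=d$, or that the $j$-th exponent of $F_a$ for $\mu$ is larger than the next one. Then $\Lambda^jF_a$ has the simple top exponent $s^\mu_j(a)$, and we apply Proposition \ref{cut} to it with $x=p$. In the resulting product all factors, apart from a bounded number, are as close to $\Lambda^jF_{a,p}$ as we wish. The upper bound in \eqref{perturb} then gives $s^\mu_j(a)\le s^p_j(a)$.

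Between consecutive such indices, including $j=0$, the sequence $s^\mu_j(a)$ is affine in $j$, while $s^p_j(a)$ is concave. So the inequality holds for all $j$. For $j=d$ we also apply it to $-a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{An upper bound on the walls}

\begin{proposition}\label{upper}
Suppose that $V_\la$ is dense in $\T$. Then $s^p_j(t)\le s^\mu_j(t)$ for every rational point $p$, every $j$, and every $t\in\ker\la$.
\end{proposition}

\begin{proof}
Passing to an exterior power and to a finite index subgroup, we may assume that $j=1$ and that $p$ is fixed. We fix $g\in\Z^k$ with $\la(g)<0$. Let $b\in\Z^k$ satisfy $\la(b)>0$. The constants $C_1,C_2,C_3$ below do not depend on $b$.

All Lyapunov functionals on $V_\la$ are positive multiples of $\la$. Hence there is $C_1$ such that, for $M=\lceil C_1N\la(b)\rceil$,
$$
\max_{0\le i\le N}\|\a_{ib+Mg}|_{V_\la}\|\to0\quad\text{as }N\to\infty.
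$$
Let $y=p+z$, where $z$ is in the unit ball of $V_\la$, and let $y'=\a_{Mg}y$. Then $F_{Nb,y'}$ is a product of $N$ maps which tend to $F_{b,p}$ uniformly as $N\to\infty$. Since $F_{Nb}=F_{-Mg}F_{Nb}F_{Mg}$, we have $\|F_{Nb,y}\|\ge e^{-C_2M}\|F_{Nb,y'}\|$. The lower bound in \eqref{perturb} now gives, uniformly in $z$,
\begin{equation}\label{onleaf}
\tfrac1N\log\|F_{Nb,p+z}\|\ge s^p_1(b)-C_3\la(b)-o(1).
\end{equation}

Let $\nu$ be the normalized Lebesgue measure on the unit ball of $V_\la$ placed at $p$. A nonzero integer covector does not vanish on $V_\la$, and $\a_b$ expands $V_\la$. By the Riemann--Lebesgue lemma, $(\a_{ib})_*\nu\to\mu$ as $i\to\infty$. Splitting $F_{Nb}$ into blocks of a fixed length $m$, we obtain
$$
\limsup_{N\to\infty}\ \frac1N\int\log\|F_{Nb,y}\|\,d\nu(y)\le\frac1m\int\log\|F_{mb,y}\|\,d\mu(y).
$$
The right side tends to $s^\mu_1(b)$ as $m\to\infty$. Comparing with \eqref{onleaf}, we see that $s^p_1(b)\le s^\mu_1(b)+C_3\la(b)$ whenever $\la(b)>0$. By homogeneity and continuity this holds on the closed half-space $\la\ge0$ in $\R^k$, and in particular on $\ker\la$.
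\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Periodic exponents and the invariant splitting}

\begin{proposition}\label{periodic}
For every rational point $p$, the functionals $\chi^p_1,\dots,\chi^p_d$ coincide with $\chi^\mu_1,\dots,\chi^\mu_d$ up to order.
\end{proposition}

\begin{proof}
First suppose that all coarse spaces are dense. We consider the quadratic form
$$
Q(t)=\sum_i\chi^p_i(t)^2-\sum_i\chi^\mu_i(t)^2 .
$$
Corollary \ref{lower} says that the numbers $\chi^p_i(t)$ majorize the numbers $\chi^\mu_i(t)$. By strict convexity of the square, $Q(t)\ge0$, with equality exactly when the two lists agree up to order. By Corollary \ref{lower} and Proposition \ref{upper}, the lists agree on $\ker\la$ for every Lyapunov functional $\la$ of $\a$. There are at least two distinct such hyperplanes. The zero set of a nonnegative quadratic form is a linear subspace, so $Q=0$. Thus the lists agree for all $t$, and hence the functionals agree.

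In general we use Lemma \ref{algebra}(b). Any two rational points are joined by a chain $p_0,\dots,p_r$ of rational points with $p_i-p_{i-1}\in\T_i$. The stabilizer of $p_{i-1}$ acts on $p_{i-1}+\T_i$ by automorphisms, with $p_{i-1}$ as the origin, and the first case applies to this action. Hence $p_{i-1}$ and $p_i$ have the same functionals, and so do all rational points. By Theorem \ref{kalinin} these are the functionals of $\mu$.
\end{proof}

Let $\chi_1,\dots,\chi_l$ be the distinct functionals among the $\chi^\mu_i$. That constant periodic exponents give a dominated splitting is a theorem of DeWitt and Gogolev \cite{DG}. In our situation it follows quickly from Proposition \ref{cut}, so we include the argument.

\begin{proposition}\label{splitting}
There is a H\"older $F$-invariant splitting $\E=\E^1\oplus\dots\oplus\E^l$ such that for every Anosov element $b$ and every $\e>0$
\begin{equation}\label{subexp}
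\|F_{jb}|_{\E^i}\|\le C_{b,\e}\,e^{j\chi_i(b)+\e|j|}\quad\text{for all }j\in\Z.
\end{equation}
\end{proposition}

\begin{proof}
We fix an Anosov element $a$ at which the $\chi_i$ take distinct values, and write $f=\a_a$ and $s_j=s^\mu_j(a)$. By Proposition \ref{periodic} and Theorem \ref{kalinin},
\begin{equation}\label{unifupper}
\|\Lambda^jF_{Na,x}\|\le C_\e e^{N(s_j+\e)}\quad\text{for all $j$, $x$, and $N\ge0$}.
\end{equation}
Let $j$ be an index at which the exponents have a gap, that is, $s_{j+1}+s_{j-1}<2s_j$. We write $G^N=\Lambda^jF_{Na}$.

Given $x$ and $N$, we apply Proposition \ref{cut} to $G$ and the orbit segment of length $3N$ starting at $f^{-N}x$. Let $y$ be the image under $f^N$ of the resulting point. Then $\dist(f^ix,f^iy)\le C\theta^N$ for $0\le i\le N$. Estimating the first and last thirds of the product by \eqref{unifupper}, we get
$$\|G^N_y\|\ge C_\e^{-1}e^{N(s_j-2\e)}.$$
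On the other hand, a telescoping sum and \eqref{unifupper} give
$$\|G^N_x-G^N_y\|\le C_\e N\theta^{\b N}e^{N(s_j+\e)}.$$
If $\e$ is small, the second quantity is negligible compared with the first. So $\|G^N_x\|\ge C_\e^{-1}e^{N(s_j-2\e)}$ for all $x$ and all large $N$.

The ratio of the $(j+1)$-st and the $j$-th singular values of $F_{Na,x}$ equals
$$
\frac{\|\Lambda^{j+1}F_{Na,x}\|\,\|\Lambda^{j-1}F_{Na,x}\|}{\|\Lambda^jF_{Na,x}\|^2}\le C_\e\,e^{N(s_{j+1}+s_{j-1}-2s_j+6\e)}.
$$
By Theorem \ref{BG}, $F_a$ has a dominated splitting at each gap. Together these give a H\"older splitting $\E^1\oplus\dots\oplus\E^l$, where $\E^i$ corresponds to the exponent $\chi_i(a)$. By uniqueness it is preserved by every $F_b$. Since $a$ separates the functionals, Proposition \ref{periodic} shows that $\chi_i$ is the only functional on $\E^i$ at any rational point. Now \eqref{subexp} follows from Theorem \ref{kalinin} applied to $b$ and $-b$.
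\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Theorems \ref{classification} and \ref{exponents}}
It suffices to consider one sub-bundle $\E^i$. Multiplying $F_a$ by $e^{-\chi_i(a)}$, we may assume that $\E=\E^i$ and that \eqref{subexp} holds with $\chi_i=0$.

{\bf Holonomies.} For an Anosov element $b$ and $z\in V^s_b$ we define
$$
T_z|_{\E_x}=\lim_{j\to\infty}(F_{jb,x+z})^{-1}\circ F_{jb,x}:\ \E_x\to\E_{x+z}.
$$
By \eqref{subexp} the limit exists and the convergence is exponential, as in \cite[Proposition 4.2]{KS13}. The bundle automorphism $T_z$ covers the translation by $z$ and is H\"older jointly in $x$ and $z$. The map $z\mapsto T_z$ is a homomorphism on $V^s_b$.

On any invariant subspace of $V^s_b$, this is the only family that satisfies $F_bT_z=T_{\a_bz}F_b$ and $\|T_z-\Id\|\le C|z|^\b$ for small $z$. Indeed, the difference of two such families is at most $C_\e e^{\e j}|\a_{jb}z|^\b$ for all large $j$. Since the cocycle is commutative, uniqueness implies that
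\begin{equation}\label{equivT}
F_gT_zF_g^{-1}=T_{\a_gz}\quad\text{for all }g\in\Z^k.
\end{equation}
It then also implies that $T_z$ does not depend on $b$. Using \eqref{equivT} with $g=jb$ and $j$ of order $\log(2+|z|)$, we obtain
\begin{equation}\label{subpoly}
\|T_z\|\le C_\e(1+|z|)^\e\quad\text{for every }\e>0.
\end{equation}

{\bf Commutators.} Holonomies along coarse spaces that are not opposite commute. Let $V_\la$ and $V_{-\la}$ be opposite. We denote by $\A$ the algebra of continuous endomorphisms of $\E$ that cover the identity and commute with the holonomies along all coarse spaces in $V'_\la$. Since $V'_\la$ is dense, an element of $\A$ is determined by its value at $0$. So $\A$ is finite dimensional.

The maps $F_g$ and $T_z$, $z\in V_{\pm\la}$, act on $\A$ by conjugation. The action of $V_\la$ is a continuous finite dimensional representation, so $\|\Ad T_z-\Id\|\le C|z|$ on $\A$ for small $z$. For an Anosov element $b$ that contracts $V_\la$, \eqref{equivT} and \eqref{subexp} give
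$$
\|\Ad T_z-\Id\|\le C_\e e^{\e j}|\a_{jb}z|\to0\quad\text{as }j\to\infty.
$$
Hence $V_\la$ acts trivially on $\A$, and so does $V_{-\la}$.

For $z\in V_\la$ and $z'\in V_{-\la}$ the commutator $T_zT_{z'}T_z^{-1}T_{z'}^{-1}$ belongs to $\A$. Therefore it is central in the group generated by all holonomies. It follows that it is multiplicative in $z$ and in $z'$, and so it equals $\exp\Omega(z,z')$ with $\Omega$ bilinear. We extend $\Omega$ to an alternating map on $\R^n$ which vanishes on pairs of coarse spaces that are not opposite. Its values commute with each other and with all holonomies.

For $z\in\R^n$ with coarse components $z_1,\dots,z_r$ we set
$$
T_z=\exp\Big(-\tfrac12\sum_{i<j}\Omega(z_i,z_j)\Big)\,T_{z_1}\cdots T_{z_r}.
$$
Then \eqref{equivT} holds for all $z\in\R^n$, and
\begin{equation}\label{heis}
T_zT_{z'}=\exp\left(\tfrac12\Omega(z,z')\right)T_{z+z'}.
\end{equation}

By \eqref{subpoly}, for $z\in V_\la$ and $z'\in V_{-\la}$ the group $\exp(t\,\Omega(z,z'))$ grows more slowly than any power of $|t|$. Hence the values of $\Omega$ are simultaneously diagonalizable over $\C$, with imaginary eigenvalues. In particular, \eqref{subpoly} holds for all $z\in\R^n$. We obtain a continuous $T$-invariant splitting
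$$
\E\otimes\C=\bigoplus_\omega\E^\omega,\qquad\Omega=2\pi i\,\omega\cdot\Id\ \text{ on }\E^\omega,
$$
over a finite set of real alternating forms $\omega$. By \eqref{equivT} this set is $\a$-invariant and $F$ permutes the summands accordingly. Let $\Gamma$ be the finite index subgroup that fixes each of these forms.

{\bf Monodromy.} For $m,m'\in\Z^n$ the maps $T_m$ and $T_{m'}$ preserve the fiber $\E^\omega_0$ over $0$. Their commutator there is $e^{2\pi i\omega(m,m')}\Id$, and it has determinant one. So each $\omega$ is rational, and we can choose $q$ so that all of them are even on $q\Z^n$.

By \eqref{heis}, $m\mapsto T_m$ is then a representation of $q\Z^n$ on $\E_0\otimes\C$. It is diagonalizable with unitary characters by \eqref{subpoly}. The finite set of these characters is $\a$-invariant by \eqref{equivT}. A character with a finite orbit under a hyperbolic matrix has finite order. Replacing $q$ by a multiple, we may therefore assume that $T_m=\Id$ on $\E_0$ for all $m\in q\Z^n$.

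{\bf The conjugacy.} We define
$$\Psi(z,w)=T_zw,\qquad z\in\R^n,\ w\in\E^\omega_0.$$
This map is locally H\"older. By \eqref{heis}, $T_zw=T_{z+m}(e^{\pi i\omega(z,m)}w)$ for $m\in q\Z^n$. Comparing with \eqref{theta}, we see that $\Psi$ is an isomorphism from $\Theta_\omega\otimes\E^\omega_0$ to the pullback of $\E^\omega$ to $\T^{(q)}$. By \eqref{equivT},
$$
F_g\Psi(z,w)=\Psi(\a_gz,\,F_{g,0}w).
$$
This proves the first part of Theorem \ref{classification}, with the constant cocycles given by $F_{g,0}$, $g\in\Gamma$. If \eqref{noform} holds, then $\Omega=0$. The same formula for $\Psi$, with $w$ in the real fiber $\E_0$, then conjugates $F$ to $g\mapsto F_{g,0}$ for all $g\in\Z^k$.

Finally, the commuting maps $F_{g,0}$ have all eigenvalues of modulus one, so their norms are at most $C(1+|g|)^{d-1}$. The theta cocycles are isometric and $\Gamma$ has finite index. Hence the same bound holds for $F_g$ and $F_{-g}$ on all fibers, and Theorem \ref{exponents} follows. \qed

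%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Example}\label{example}
Let $\a'$ be the action of $\Z^2$ on a three dimensional torus by two independent units of a totally real cubic field. The direct sum of $\a'$ and its inverse transpose is an Anosov action without rank one factors, and it preserves the standard symplectic form $\omega$ on $\R^6$. The cocycle $\Theta_{2\omega}$, viewed as a real cocycle of rank two, is smooth and isometric. The Euler class of its bundle is nonzero and remains so on every finite cover. Hence it is not conjugate to a constant cocycle on any of them. The same construction applies, over a finite index subgroup, whenever \eqref{noform} fails.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Theorem \ref{smooth}}
The bundle $\E$ is continuously trivial, hence smoothly trivial. So the conjugacy is a $\b$-H\"older map $\Psi:\T\to GL(d,\R)$ with
\begin{equation}\label{conj}
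\Psi(\a_gx)\rho(g)=F_{g,x}\Psi(x),
\end{equation}
where $F_{g,x}$ is smooth in $x$. We may assume that $\b\le1/2$. We write $\Delta_w\Psi(x)=\Psi(x+w)-\Psi(x)$.

Fix a coarse space $V_\la$. For a non-integer $\sigma>0$ we say that $(P_\sigma)$ holds if for some integer $r>\sigma$
$$\sup_x\|\Delta^r_w\Psi(x)\|\le C|w|^\sigma\quad\text{for all }w\in V_\la.$$
By Marchaud's inequality \cite[Chapter 2]{DL}, applied on lines, $(P_\sigma)$ implies that $\|\Delta^j_w\Psi\|\le C_j|w|^{\min\{j,\sigma\}}$ for every $j\ge1$. Property $(P_\b)$ holds. We will show that $(P_\sigma)$ implies $(P_{\sigma'})$ for all non-integer $\sigma'\le\sigma+\b$.

This suffices. Indeed, $(P_\sigma)$ gives $\|\hat\Psi(\zeta)\|\le C\|\zeta|_{V_\la}\|^{-\sigma}$ for the Fourier coefficients, by taking the shortest $w\in V_\la$ with $\zeta(w)=1/2$. If this holds for all $\sigma$ and all coarse spaces, then $\Psi$ is $C^\infty$.

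Assume $(P_\sigma)$, fix an integer $r\ge\sigma+2$, and set
$$m(x,w)=\Psi(x)^{-1}\Delta^r_w\Psi(x),\qquad w\in V_\la.$$
This function is bounded and $\b$-H\"older in $x$, uniformly in $w$. We apply $\Delta^r_w$ to \eqref{conj} and use the Leibniz rule for differences. Every term in which $F_g$ is differenced at least once is $O(|w|^{\sigma+1})$. Hence for each $g$ and for bounded $w$
\begin{equation}\label{recursion}
m(\a_gx,\a_gw)=\rho(g)\,m(x,w)\,\rho(g)^{-1}+O(|w|^{\sigma+1}).
\end{equation}

We split the space of matrices into $\Ad\rho$-invariant subspaces according to the Lyapunov functionals $\xi$ of $\Ad\rho$, and denote by $m_\xi$ the components of $m$. If $\la(g)<0$, then $|\a_{jg}w|\le C|w|$ for $j\ge0$. Iterating \eqref{recursion}, we obtain
\begin{equation}\label{iterated}
m_\xi(x,w)=\Ad\rho(-jg)\,m_\xi(\a_{jg}x,\a_{jg}w)+O\Big(|w|^{\sigma+1}\sum_{i=1}^ji^Ce^{-i\xi(g)}\Big).
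\end{equation}
We claim that for each $\xi$ and all small $w$
\begin{equation}\label{osc}
\sup_{x,y\in\T}\|m_\xi(x,w)-m_\xi(y,w)\|\le C|w|^{\sigma+1/2}.
\end{equation}

{\bf Case 1.} Suppose that $\xi$ is not a multiple of $\la$. We choose $g$ with $\la(g)<0<\xi(g)$ and let $j\to\infty$ in \eqref{iterated}. This gives $m_\xi=O(|w|^{\sigma+1})$.

{\bf Case 2.} Suppose that $\xi$ is a multiple of $\la$, possibly zero. By Lemma \ref{algebra}(a) there is $A$ such that the ball of radius $|w|^{-A}$ in $V'_\la$ is $|w|^{(\sigma+1)/\b}$-dense in $\T$. Since $m$ is H\"older in $x$, it suffices to prove \eqref{osc} for $y=x+z$, where $z$ lies in one coarse space $V_{\la'}\subset V'_\la$ and $|z|\le C|w|^{-A}$.

The functionals $\la$ and $\la'$ are not proportional. So we can choose $g$ such that $\la(g)<0$, the element $g$ contracts $V_{\la'}$ at an exponential rate $\kappa>0$, and $|\xi(g)|/\kappa$ is as small as we wish. We take the least $j$ with $e^{-\kappa j}\le|w|^{A+(\sigma+1)/\b}$. Then $|\a_{jg}z|^\b\le C|w|^{\sigma+1}$. Subtracting \eqref{iterated} at $x$ and at $x+z$, we get
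$$
\|m_\xi(x+z,w)-m_\xi(x,w)\|\le Cj^Ce^{j|\xi(g)|}\,|w|^{\sigma+1}.
$$
Here $j$ is of order $\kappa^{-1}|\log|w||$. If $|\xi(g)|/\kappa$ is small enough in terms of $A$, $\sigma$, and $\b$, the right side is at most $C|w|^{\sigma+1/2}$. This proves \eqref{osc}.

Finally,
$$
\Delta^{r+1}_w\Psi(x)=\Psi(x+w)\big(m(x+w,w)-m(x,w)\big)+\Delta_w\Psi(x)\,m(x,w).
$$
The first term is $O(|w|^{\sigma+1/2})$ by \eqref{osc}, and the second is $O(|w|^{\sigma+\b})$. This gives $(P_{\sigma'})$ and completes the proof. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Proof of Corollary \ref{groups}}
Theorem \ref{classification} gives a H\"older map $\Psi:\T^{(q)}\to GL(d,\R)$ such that $B(a,x)=\Psi(\a_ax)\rho(a)\Psi(x)^{-1}$. We normalize it by $\Psi(0)=\Id$, so that $\rho(a)=B(a,0)$. If $B$ is smooth, then so is $\Psi$ by Theorem \ref{smooth}. It remains to show that $\Psi$ takes values in $G$.

By Chevalley's theorem, $G$ is the stabilizer of a line $\ell_0$ in a rational representation $R$ of $GL(d,\R)$. Since $B$ takes values in $G$, the continuous map $\phi(x)=R(\Psi(x))^{-1}\ell_0$ to the projective space satisfies
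$$\phi(\a_ax)=R(\rho(a))\,\phi(x).$$
Let $a$ be Anosov. For a.e.\ $x$ the point $\phi(x)$ is recurrent under $R(\rho(a))$. The recurrent set of a projective transformation is a finite union of disjoint projective subspaces, and on it the transformation is an isometry for a suitable metric. As $\a_a$ is mixing, it has no nontrivial isometric factors. Hence $\phi$ is constant a.e., and by continuity $\phi(x)=\phi(0)=\ell_0$ for all $x$. Thus $\Psi(x)\in G$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{KS13}

\bibitem[BP]{BP} L. Barreira, Ya. Pesin.
{\em Nonuniform hyperbolicity.} Encyclopedia of Mathematics and Its Applications, 115, Cambridge University Press, 2007.

\bibitem[BG]{BG} J. Bochi, N. Gourmelon.
{\em Some characterizations of domination.} Math. Z., 263 (2009), 221--231.

\bibitem[BFH]{BFH} A. Brown, D. Fisher, S. Hurtado.
{\em Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T).} Annals of Mathematics, 196 (2022), 891--940.

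\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz, Z. Wang.
{\em Smooth ergodic theory of $\Z^d$-actions.} Journal of Modern Dynamics, 19 (2023), 455--540.

\bibitem[Bu]{Bu} C. Butler.
{\em Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems.} Israel J. Math., 227 (2018), 27--61.

\bibitem[DK]{DK} D. Damjanovi\'c, A. Katok.
{\em Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions.} Discrete Contin. Dyn. Syst., 13 (2005), 985--1005.

\bibitem[DX]{DX} D. Damjanovi\'c, D. Xu.
{\em Diffeomorphism group valued cocycles over higher-rank abelian Anosov actions.} Ergodic Theory Dynam. Systems, 40 (2020), 117--141.

\bibitem[DL]{DL} R. DeVore, G. Lorentz.
{\em Constructive approximation.} Springer-Verlag, Berlin, 1993.

\bibitem[DG]{DG} J. DeWitt, A. Gogolev.
{\em Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms.} Geom. Funct. Anal., 34 (2024), 1370--1398.

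\bibitem[FKS]{FKS} D. Fisher, B. Kalinin, R. Spatzier.
{\em Global rigidity of higher rank Anosov actions on tori and nilmanifolds.} J. Amer. Math. Soc., 26 (2013), 167--198.

\bibitem[K]{K} B. Kalinin.
{\em Liv\v{s}ic theorem for matrix cocycles.} Annals of Mathematics, 173 (2011), 1025--1042.

\bibitem[KS13]{KS13} B. Kalinin, V. Sadovskaya.
{\em Cocycles with one exponent over partially hyperbolic systems.} Geom. Dedicata, 167 (2013), 167--188. arXiv:1111.3400.

\bibitem[KS26]{KS26} B. Kalinin, V. Sadovskaya.
{\em Periodic data rigidity for cocycles and hyperbolic automorphisms.} Preprint, arXiv:2604.13401.

\bibitem[KN]{KN} A. Katok, V. Ni\c tic\u a.
{\em Rigidity in higher rank abelian group actions, Volume I.} Cambridge Tracts in Mathematics, 185, Cambridge University Press, 2011.

\bibitem[KNT]{KNT} A. Katok, V. Ni\c tic\u a, A. T\"or\"ok.
{\em Non-abelian cohomology of abelian Anosov actions.} Ergodic Theory Dynam. Systems, 20 (2000), 259--288.

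\bibitem[KSp]{KSp} A. Katok, R. Spatzier.
{\em First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity.} Publ. Math. IH\'ES, 79 (1994), 131--156.

\bibitem[NT]{NT} V. Ni\c tic\u a, A. T\"or\"ok.
{\em Cocycles over abelian TNS actions.} Geom. Dedicata, 102 (2003), 65--90.

\bibitem[RW]{RW} F. Rodriguez Hertz, Z. Wang.
{\em Global rigidity of higher rank abelian Anosov algebraic actions.} Invent. Math., 198 (2014), 165--209.

\end{thebibliography}
\end{document}
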